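\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{assum}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sy}{\mathbb S}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\Gb}{\overline G}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\supp}{supp}

\title{\bf Gaussian forcing and the $C^1$ regularity of homogenized fully nonlinear elliptic operators}
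\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the effective operator in the stochastic homogenization of fully nonlinear uniformly elliptic equations. Bellman and Isaacs operators are only Lipschitz continuous in the Hessian, and homogenization alone need not remove their corners. We prove that an independent Gaussian forcing with positive spectral density, however weak, makes the effective operator continuously differentiable. The result holds in every dimension $d\ge2$ under a finite range of dependence. It requires neither convexity nor differentiability of the original operator. The derivative is the effective coefficient of a linearized problem, which we construct by differentiating the corrector with respect to the noise. As applications we obtain partial regularity for homogenized Isaacs equations, and a quenched limit theorem for optimally controlled diffusions.
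\end{abstract}

\noindent{\bf Keywords.} Stochastic homogenization, Bellman and Isaacs equations, effective operator, regularization by noise, volatility control.

\medskip
\noindent{\it 2020 AMS Mathematics subject classification:} 35B27, 35J60, 35R60, 60K37, 93E20

\section{Introduction}

Homogenization replaces an equation with rapidly oscillating random coefficients by a deterministic one. For linear elliptic equations in nondivergence form the theory goes back to Papanicolaou-Varadhan \cite{PV}. Fully nonlinear equations, which describe the control of a diffusion through its volatility and the corresponding zero-sum games, were treated by Evans \cite{Evans} in periodic media and by Caffarelli-Souganidis-Wang \cite{CSW} in random media. Rates of convergence are due to Caffarelli-Souganidis \cite{CS} and Armstrong-Smart \cite{AS1}.

We consider the Dirichlet problem
\begin{equation}\label{pde}
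F\Big(D^2u^\e,\frac x\e\Big)-g\Big(\frac x\e\Big)=f(x)\ \text{ in }U,\qquad u^\e=u_0\ \text{ on }\partial U,
\end{equation}
where $F$ is a uniformly elliptic operator, possibly random, and $g$ is a stationary Gaussian field. As $\e\to0$, the solution converges to that of
\begin{equation}\label{hom}
\Gb(D^2\bar u)=f\ \text{ in }U,\qquad \bar u=u_0\ \text{ on }\partial U.
\end{equation}
The effective operator $\Gb$ is uniformly elliptic, hence Lipschitz continuous, and it is convex when $F$ is. As pointed out in the introduction of Armstrong-Smart \cite{AS2}, hardly anything is known about effective operators in nondivergence form beyond such inherited properties. The first question is whether $\Gb$ is differentiable. Without a derivative, \eqref{hom} cannot be linearized and does not determine an optimal effective diffusion matrix. Since $F$ typically has corners, a positive answer must come from the disorder. To our knowledge, it has remained open whether disorder can have this effect in any dimension $d\ge2$.

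More is known in two neighboring settings. For nonlinear equations in divergence form, Armstrong-Ferguson-Kuusi \cite{AFK,AFK2} proved that linearization commutes with homogenization, and that the effective Lagrangian inherits the smoothness of the original one; see also Fischer-Neukamm \cite{FN}. These results start from smooth nonlinearities. For Hamilton-Jacobi equations and growth models, the analogous question is the differentiability of the shape function. It was answered in continuous-space models by Bakhtin-Dow \cite{BD}, and recently in planar lattice models, see \cite{OAI} and Janjigian-Rassoul-Agha-Sepp\"al\"ainen \cite{JRS}. All these models are convex. For fully nonlinear elliptic equations, Finlay-Oberman \cite{FO} computed several periodic examples, in some of which the corners survive homogenization.

Our main result, Theorem \ref{thm-main}, is that $\Gb$ is of class $C^1$ for \emph{every} uniformly elliptic $F$ with a finite range of dependence, provided that $g$ has compactly supported covariance and positive spectral density. The amplitude of $g$ may be arbitrarily small. If $F$ does not depend on $x$, then $D\Gb$ has a modulus of continuity that does not depend on $F$. The partial regularity theorem of Armstrong-Silvestre-Smart \cite{ASS} then applies to the effective equation, even when it does not apply to $F$ itself. If $F$ is convex, we also show that all asymptotically optimal controlled processes converge in law to the diffusion with matrix $D\Gb(D^2\bar u)$.

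The usual route to such results is to homogenize the linearized equation, whose coefficients are the derivatives of $F$ at the Hessian of the corrector. Here these coefficients need not exist. Moreover, nondivergence equations with measurable coefficients lack a uniqueness theory when $d\ge3$. We therefore construct the \emph{inverse} of the linearized operator directly. By Harnack's inequality, the corrector depends on local perturbations of $g$ in a Lipschitz way, modulo affine functions. By Rademacher's theorem it is then almost surely differentiable in $g$, and its derivative is a linear potential operator $T$. Using a random perturbation to rule out degeneracy is in the spirit of Aizenman-Wehr \cite{AW} and Ma\~n\'e \cite{Mane}. A localization argument shows that $T$ also controls the response to a change of the macroscopic Hessian. This gives the differentiability of $\Gb$.

In the nonconvex case a second idea is needed for the continuity of $D\Gb$. When the Hessian varies, we only know that the operators $T$ converge weakly as random variables. However, $T$ is a Jacobian with respect to the noise, so its $2\times2$ minors converge weakly as well. The minor formed from two distant regions of space measures a variance, and this forces the effective coefficients to converge.

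The argument is qualitative. It gives no explicit modulus for $D\Gb$, and we do not know whether $\Gb$ is smoother than $C^1$.

Section \ref{sect-model} introduces linear models, which replace linearized equations, and homogenizes them. Section \ref{sect-main} contains the assumptions and the main results. The linearization is constructed in Section \ref{sect-lin}, the $C^1$ regularity is proved in Section \ref{sect-C1}, and the controlled diffusions are treated in Section \ref{sect-control}. Three technical proofs are collected in the Appendix.

\section{Linear models}\label{sect-model}

\subsection{The basic setting}

Fix $d\ge2$ and $\Lambda>1$. Let $\Sy$ be the space of symmetric $d\times d$ matrices with the operator norm, and let $Q:=[0,1)^d$. For $E\in\Sy$ put $q_E(x):=\frac12x\cdot Ex$ and
\[
\cP^+(E):=\max_{I\le a\le\Lambda I}\tr(aE),\qquad \cP^-(E):=\min_{I\le a\le\Lambda I}\tr(aE).
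\]
The letter $\ell$ denotes an affine function. For $v\in C(\R^d)$ we set $\Pi v:=v-\ell$, where $\ell$ agrees with $v$ at $0,e_1,\dots,e_d$. Unless stated otherwise, convergence of functions is locally uniform. We write $C_c$ for $C_c(\R^d)$.

Differential inequalities are understood in the viscosity sense. For continuous $v$ and $h$ we write
\[
v\in\cS(h)\qquad\text{if}\qquad \cP^-(D^2v)\le h\le\cP^+(D^2v).
\]
This relation is preserved under convergence of $(v,h)$. We use the Alexandrov-Bakelman-Pucci (ABP) estimate and the Harnack and H\"older estimates of Krylov-Safonov, see \cite[Chapters 3 and 4]{CC}. In particular, if $v_n\in\cS(h_n)$ and $v_n,h_n$ are locally uniformly bounded, then $(v_n)$ has a convergent subsequence.

The following weighted form of the ABP estimate is proved in the Appendix.

\begin{lem}\label{lem-ABP}
There are $c,C>0$, depending only on $d,\Lambda$, with the following property. Let $\delta>0$, and let $v,h$ be continuous on $\R^d$, with $v$ of polynomial growth. If $\cP^+(D^2v)\ge\delta^2v-|h|$, then
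\[
\delta^2v(y)\le C[h]_\delta(y),\qquad\text{where}\quad [h]_\delta(y):=\Big(\int\delta^de^{-c\delta|x-y|}|h(x)|^d\,dx\Big)^{1/d}.
\]
In particular, $v\in\cS(\delta^2v+h)$ implies $\delta^2|v|\le C[h]_\delta$.
\end{lem}

Suppose that $\Z^d$ acts on a probability space by measure preserving maps $\tau_z$. A random field $h$ is \emph{stationary} if $h(x+z,\omega)=h(x,\tau_z\omega)$ a.s. for each $z\in\Z^d$. We set $\|h\|:=(\E\int_Q|h|^d\,dx)^{1/d}$. The values of $[h]_\delta$ on a cube of side $1/\delta$ are comparable to each other. Hence, for stationary $h$, $\delta\le1$ and any such cube $Q'$,
\begin{equation}\label{stat}
\E\sup_{Q'}\,[h]_\delta^d\le C\|h\|^d.
\end{equation}

\subsection{Homogenization of linear models}

For a linear operator $L=\tr(a(x)D^2)$ one can consider a potential $T=L^{-1}$ and the approximate correctors, which solve $L(q_E+\chi)=\lambda^2\chi$. The next definition keeps these objects and discards the coefficients. Throughout, $\lambda$ ranges over $\{2^{-j}:j\ge0\}$, and $C_0=C_0(d,\Lambda)$ is the constant of Lemma \ref{lem-Lip} below.

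\begin{defn}\label{defn-model}
A \emph{linear model} is a pair $(T,\chi)$. Here $T:C_c\to C(\R^d)$ is linear with $\Pi T=T$, and $\chi=(\chi^\lambda_E)$ is a family of continuous functions which is linear in $E\in\Sy$. We require:

\noindent(i) $\inf_\ell\sup_{B_r}|Th-\ell|\le C_0r\|h\|_{L^d}$ whenever $\supp h\subset B_r$, and $\lambda^2|\chi_E^\lambda|\le d\Lambda|E|$;

\noindent(ii) $v\in\cS(h)$ for every $(v,h)$ in the linear span of all the pairs $(Th',h')$, $h'\in C_c$, and $(q_E+\chi_E^\lambda,\lambda^2\chi^\lambda_E)$.

\noindent A random linear model is \emph{stationary} if the law of $\chi$ is invariant under integer translations.
\end{defn}

We give the set of linear models the topology of convergence of each $Th$ and each $\chi^\lambda_E$. By (i), $T$ is determined by its values on a fixed countable set. By the H\"older estimate and the stability of $\cS$, the set of linear models is therefore compact and metrizable.

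For $h,k\in C_c$ and $\psi,\psi'\in C_c^\infty(\R^d)$, and with $\psi_R:=\psi(\cdot/R)$, we define
\[
X(h,k):=\int k\,Th\,dx,\qquad X^R(\psi,\psi'):=X\big(\psi_R,R^{-d}\Delta\psi'_R\big).
\]
For a positive definite matrix $a$, and with the unitary Fourier transform, we put
\[
X_a(\psi,\psi'):=\int\frac{|p|^2}{p\cdot ap}\,\widehat\psi(p)\,\overline{\widehat{\psi'}(p)}\,dp.
\]

\begin{prop}\label{prop-model}
For every stationary random linear model there is a random matrix $a$, with $I\le a\le\Lambda I$, which is a translation invariant function of $\chi$ and satisfies:

\noindent(i) $\|\lambda^2\chi_E^\lambda-\tr(aE)\|\to0$ as $\lambda\to0$, for every $E\in\Sy$;

\noindent(ii) $X^R(\psi,\psi')\to X_a(\psi,\psi')$ boundedly and in probability, as $R=1/\lambda\to\infty$.
\end{prop}

\begin{proof}
(i) We follow the classical proof of the mean ergodic theorem, working on the canonical space $\Omega'$ of $\chi$. Put $f^\lambda_E:=\lambda^2\chi^\lambda_E$. Since $q_E+\chi^\lambda_E\in\cS(f^\lambda_E)$, the H\"older estimate at scale $1/\lambda$ gives, for some $\beta>0$,
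\begin{equation}\label{holder}
|f^\lambda_E(x)-f_E^\lambda(y)|\le C|E|(\lambda|x-y|)^\beta .
\end{equation}
Choose $\lambda_n\to0$ such that $f_E^{\lambda_n}$ converges weakly in $L^d(\Omega'\times Q)$ for every $E$. The limit $b_E$ is linear in $E$. By \eqref{holder} it does not depend on $x$ and is translation invariant. Write $b_E=\tr(aE)$ with $a\in\Sy$.

Fix $E$ and $\eta>0$. By Mazur's lemma there are finite convex combinations $\tilde\chi=\sum\theta_n\chi_E^{\lambda_n}$ and $\tilde f=\sum\theta_nf_E^{\lambda_n}$ with $\|\tilde f-b_E\|\le\eta$. By Definition \ref{defn-model}(ii), the bounded function $v:=\chi^\lambda_E-\tilde\chi-\lambda^{-2}b_E$ satisfies
\[
v\in\cS(f_E^\lambda-\tilde f)=\cS\big(\lambda^2v+\lambda^2\tilde\chi+b_E-\tilde f\big).
\]
Lemma \ref{lem-ABP} and \eqref{stat} give $\|\lambda^2v\|\le C\lambda^2\|\tilde\chi\|+C\eta$. Since $f^\lambda_E-b_E=\lambda^2v+\lambda^2\tilde\chi$, we get $\limsup_{\lambda\to0}\|f^\lambda_E-b_E\|\le C\eta$. This proves (i).

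(ii) Put $v^R:=\Pi\big[R^{-2}(T\psi_R)(R\,\cdot)\big]$. Then $X^R(\psi,\psi')=\int v^R\Delta\psi'$ and $v^R\in\cS(\psi)$. Moreover,
\begin{equation}\label{growth}
\inf_\ell\sup_{B_r}|v^R-\ell|\le C_0r\|\psi\|_{L^d}\qquad\text{whenever }\supp\psi\subset B_r.
\end{equation}
So $X^R(\psi,\psi')$ is bounded and $(v^R)$ is precompact. By (i), stationarity and \eqref{holder}, every sequence $R\to\infty$ has a subsequence along which, almost surely, $f^\lambda_E(R\,\cdot)\to\tr(aE)$ for all $E$. Fix such a realization, and let $v$ be a limit point of $v^R$ along this subsequence. Note that $R^{-2}(q_E+\chi_E^\lambda)(R\,\cdot)=q_E+f^\lambda_E(R\,\cdot)$. Rescaling Definition \ref{defn-model}(ii) and passing to the limit, we get
\[
q_E\in\cS(\tr(aE)),\qquad v-q_E\in\cS(\psi-\tr(aE))\qquad\text{for all }E\in\Sy.
\]
The first relation gives $I\le a\le\Lambda I$. If a smooth function touches $v$ at a point, we apply the second relation with $E$ equal to its Hessian at that point. This shows that $\tr(aD^2v)=\psi$. By \eqref{growth} and Liouville's theorem, $v$ differs by an affine function from the Newtonian potential of $\psi$ for the operator $\tr(aD^2)$. Hence $\int v\Delta\psi'=X_a(\psi,\psi')$, which proves (ii).
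\end{proof}

\section{The main results}\label{sect-main}

\subsection{The effective operator and the corrector}

\begin{assum}\label{assum-F}
$F:\Sy\times\R^d\to\R$ is a random function with the following properties, for some constants $L$ and $r_0$.

\noindent(i) $\cP^-(A-B)\le F(A,x)-F(B,x)\le\cP^+(A-B)$.

\noindent(ii) $|F(0,x)|\le L$ and $|F(A,x)-F(A,y)|\le L(1+|A|)|x-y|$.

\noindent(iii) The law of $F$ is invariant under integer translations in $x$. The restrictions of $F$ to two sets of points $x$ at distance at least $r_0$ are independent.
\end{assum}

\begin{assum}\label{assum-g}
$g$ is a centered stationary Gaussian field, independent of $F$. Its covariance $K(x):=\E[g(0)g(x)]$ is H\"older continuous and compactly supported, and $\widehat K(p)>0$ for all $p\in\R^d$.
\end{assum}

Deterministic operators, constant or periodic in $x$, are included. An admissible covariance is $K(x)=\sigma^2e^{-|x|^2}(\rho*\rho)(x)$, for any $\sigma>0$ and any even nonzero real $\rho\in C_c^\infty(\R^d)$. Both assumptions are in force from now on, and we write $G(A,x):=F(A,x)-g(x)$.

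We take $\omega=(F,g)$ in the canonical space $\Omega$. Its first factor is the compact set of operators satisfying (i) and (ii). Its second factor is the space of continuous functions which are $o(|x|)$ at infinity, with norm $\sup|g|/(1+|x|)$. Almost surely $g$ is locally H\"older continuous. The finite range of dependence makes the action of $\Z^d$ ergodic.

Under (i) and (ii), the comparison principle holds and Dirichlet problems in balls are solvable; see Ishii-Lions \cite[Section III]{IL}. We use two standard consequences, for continuous functions.

\medskip
\noindent(P1) If $G(D^2u_i,x)=h_i$ for $i=1,2$, then $u_1-u_2\in\cS(h_1-h_2)$.

\smallskip
\noindent(P2) If $V\ge0$, and $\underline w\le\overline w$ are a subsolution and a supersolution of $Vw-G(D^2w,x)=h$ in $\R^d$, then there is a solution between them.

\medskip
\noindent Indeed, if a smooth $\varphi$ violated (P1) at a strict touching point, then $u_2+\varphi$ would violate local comparison with $u_1$. For (P2), one solves in large balls and uses the H\"older estimate.

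For $M\in\Sy$ and $\delta>0$, let $\phi^\delta_M$ be the solution with polynomial growth of
\begin{equation}\label{massive}
\delta^2\phi^\delta_M=G(M+D^2\phi_M^\delta,x)\quad\text{in }\R^d.
\end{equation}
It exists by (P2), with barriers $\pm(C+|x|^2)$. By (P1) and Lemma \ref{lem-ABP} it is unique and grows at most linearly. By uniqueness and stability, it is stationary and depends continuously on $\omega$.

The next two propositions follow from known estimates, and are proved in the Appendix. The construction in the second one, a sum over dyadic scales, is the usual one; compare \cite{AL}.

\begin{prop}\label{prop-hom}
There is a deterministic $\Gb:\Sy\to\R$ satisfying Assumption \ref{assum-F}(i), and convex if $F$ is convex in $A$, such that the following holds. Almost surely, for all smooth bounded $U$, $f\in C(\overline U)$ and $u_0\in C(\partial U)$, the solution of \eqref{pde} converges uniformly to that of \eqref{hom}. Moreover,
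\begin{equation}\label{rate}
\E\sup_Q|\delta^2\phi_M^\delta-\Gb(M)|^d\le C\delta^{\alpha d},\qquad0<\delta\le1,
\end{equation}
where $\alpha,C>0$ depend only on $d,\Lambda,L,r_0,K$ and $|M|$.
\end{prop}

The operator $F(M+\cdot,x)$ satisfies Assumption \ref{assum-F} with a larger $L$. It is therefore enough to linearize at $M=0$. Put $\phi^\delta:=\phi_0^\delta$ and $\delta_j:=2^{-j}$. Let $\Omega_0$ be the Borel set on which $\Pi\phi^{\delta_j}$ converges, and call the limit $\phi$. We set $\cN(v):=\sup_x|\Pi v(x)|/(1+|x|^2)$.

\begin{prop}\label{prop-corr}
We have $\P(\Omega_0)=1$. Almost surely, $\delta_j^2\phi^{\delta_j}\to\Gb(0)$,
\[
G(D^2\phi,x)=\Gb(0)\ \text{ in }\R^d,\qquad \phi(x)=o(|x|^2)\ \text{ as }|x|\to\infty,
\]
and $\phi(\cdot+z,\omega)-\phi(\cdot,\tau_z\omega)$ is affine for every $z\in\Z^d$. Moreover,
\begin{equation}\label{tail}
\P\big(\cN(\phi-\phi^{\delta_j})>C\delta_j^{\beta}\big)\le C\delta_j^\beta,
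\end{equation}
where $\beta,C>0$ depend only on $d,\Lambda,L,r_0,K$.
\end{prop}

\subsection{The regularity of the effective operator}

For $h\in C_c$ we write $\phi^\delta[h]:=\phi^\delta(F,g+h)$, and $\phi[h]:=\phi(F,g+h)$ when $(F,g+h)\in\Omega_0$. Our first result constructs the linearization and shows that it commutes with homogenization.

\begin{thm}\label{thm-lin}
There is a stationary random linear model $(T,\chi)$, which is a measurable function of $(F,g)$, such that almost surely:

\noindent(i) for every $h\in C_c$, $\phi[h]$ is defined, and $t^{-1}(\phi[th]-\phi)\to Th$ as $t\downarrow0$;

\noindent(ii) for all $\lambda$, $E$ and $t>0$, there is a unique bounded continuous function $\chi^\lambda_{E,t}$ with
\begin{equation}\label{cell}
G\big(tE+D^2(\phi+t\chi^\lambda_{E,t}),x\big)=\Gb(0)+t\lambda^2\chi^\lambda_{E,t}\quad\text{in }\R^d,
\end{equation}
and $\chi^\lambda_{E,t}\to\chi_E^\lambda$ as $t\downarrow0$.

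\noindent Moreover, $\Gb$ is differentiable at $0$, and the matrix $a$ of Proposition \ref{prop-model} equals $D\Gb(0)$. With $C=C(d,\Lambda)$, we have
\begin{equation}\label{key}
\big|\tr(D\Gb(0)E)-b\big|\le C\|\lambda^2\chi^\lambda_E-b\|\qquad\text{for all }\lambda,\ E\in\Sy,\ b\in\R.
\end{equation}
\end{thm}

The main theorem of the paper is the following.

\begin{thm}\label{thm-main}
Under Assumptions \ref{assum-F} and \ref{assum-g}, $\Gb\in C^1(\Sy)$. If $F$ is deterministic and independent of $x$, then $D\Gb$ is uniformly continuous on $\Sy$, with a modulus depending only on $d$, $\Lambda$ and $K$.
\end{thm}

The theorem of \cite{ASS} concerns uniformly elliptic operators of class $C^1$ with uniformly continuous derivative. It states that their viscosity solutions are locally $C^{2,\alpha}$, for all $\alpha<1$, outside a closed set of Hausdorff dimension at most $d-\kappa$, where $\kappa=\kappa(d,\Lambda)>0$. See \cite{GH} for recent results on some classes of nondifferentiable operators. Theorem \ref{thm-main} thus has the following consequence.

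\begin{cor}
Let $F$ be any deterministic uniformly elliptic operator independent of $x$. Then every viscosity solution of $\Gb(D^2u)=0$ is locally $C^{2,\alpha}$, for all $\alpha<1$, outside a closed set of Hausdorff dimension at most $d-\kappa$.
\end{cor}

\begin{rem}
(i) Random coefficients alone do not suffice. Let $g=0$ and $F(A,x)=\theta(x)\cP^+(A)$, with a stationary field $1\le\theta\le2$. The effective operator is positively homogeneous and has the same zero set as $\cP^+$. So it is not differentiable at $0$.

(ii) The forcing must be nondegenerate in some sense. Let $F(A)=\tr A+\max(A_{22},0)$, and let $g$ be a centered ergodic field depending only on $x_1$. Then the corrector depends only on $x_1$, and $\Gb=F$.

(iii) If $F$ is deterministic and independent of $x$, Lemma \ref{lem-char} below with $\Phi=0$ gives $\sup|\Gb-F|\le CK(0)^{1/2}$. So the modulus in Theorem \ref{thm-main} must degenerate as the forcing vanishes.
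\end{rem}

\subsection{The optimally controlled diffusions}

Suppose that $F$ is convex in $A$, and let $F^*(a,x):=\sup_A\{\tr(aA)-F(A,x)\}\in[-L,\infty]$. Fix $\omega$, a smooth bounded domain $U$, a point $x_0\in U$ and $u_0\in C(\partial U)$. Let $u^\e$ and $\bar u$ solve \eqref{pde} and \eqref{hom} with $f=0$.

A \emph{control} is a continuous martingale $Y$ on some filtered probability space, with $Y_0=x_0$, $d\langle Y\rangle_t=2a_t\,dt$ and $I\le a_t\le\Lambda I$. Let $\tau$ be its exit time from $U$, and let $\mathbf E$ denote the expectation on that space. Its reward is
\[
J^\e(Y):=\mathbf E\Big[u_0(Y_\tau)-\int_0^\tau\big(F^*(a_t,Y_t/\e)+g(Y_t/\e)\big)dt\Big].
\]
It is classical that $u^\e(x_0)$ is the value of this problem. We call a family $(Y^\e)$ \emph{asymptotically optimal} if $u^\e(x_0)-J^\e(Y^\e)\to0$.

\begin{thm}\label{thm-control}
For almost every $\omega$, every asymptotically optimal family, stopped on leaving $U$, converges in law. The limit is the diffusion with generator $\tr\big(D\Gb(D^2\bar u(x))D^2\big)$, started at $x_0$ and stopped on leaving $U$.
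\end{thm}

\section{The linearization: Proof of Theorem \ref{thm-lin}}\label{sect-lin}

We first differentiate the corrector with respect to the noise. We then reduce \eqref{cell} to perturbations of the noise, and finally compare \eqref{cell} with the definition of $\Gb$.

\subsection{The derivative with respect to the noise}

For $h\in C_c$ put $\|h\|_*:=\sup_x(1+|x|)^3|h(x)|$. The next estimate is deterministic and uniform in $\delta$, although the difference $v$ itself may diverge as $\delta\to0$.

\begin{lem}\label{lem-Lip}
Let $\omega\in\Omega$, $\delta>0$ and $h,h'\in C_c$, and put $v:=\phi^\delta[h]-\phi^\delta[h']$. There are constants $C_0,C$, depending only on $d,\Lambda$, such that
\begin{align}
\osc_{B_r}v&\le C_0r\|h-h'\|_{L^d}&&\text{if }\supp(h-h')\subset B_r,\label{Lip1}\\
\sup_{B_r}|\Pi v|&\le Cr^2\|h-h'\|_*&&\text{for all }r\ge2.\label{Lip2}
\end{align}
\end{lem}

\begin{proof}
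Put $k:=h-h'$. By (P1), $v\in\cS(\delta^2v+k)$. Lemma \ref{lem-ABP} shows that $v$ vanishes at infinity and that
\begin{equation}\label{small}
\delta^2|v|\le C\delta\|k\|_{L^d}.
\end{equation}
This gives \eqref{Lip1} when $\delta r\ge1$. Suppose now that $\delta r<1$ and $v\not\equiv0$. Exchanging $h$ and $h'$ if necessary, we may assume that $m:=\max|v|=v(x_1)$ for some $x_1$. Testing with the constant $m$ gives $0\ge\delta^2m+k(x_1)$, so $x_1\in B_r$. Thus $m-v$ is nonnegative and vanishes at a point of $B_r$. Harnack's inequality and \eqref{small} yield
\[
\sup_{B_r}(m-v)\le Cr\|\delta^2v+k\|_{L^d(B_{2r})}\le Cr\|k\|_{L^d}.
\]
This proves \eqref{Lip1}.

For general $k$, use a dyadic partition of unity to write $k$ as a finite sum $\sum_{i\ge0}k_i$, with $\supp k_i\subset B_{2^{i+1}r}$ and $|k_i|\le C8^{-i}\|k\|_*$. Pass from $h'$ to $h$ by adding the $k_i$ one at a time. By \eqref{Lip1},
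\[
\osc_{B_r}v\le C\sum_{i\ge0}(2^ir)^28^{-i}\|k\|_*\le Cr^2\|k\|_*.
\]
The case $r=2$ bounds the slope of $v-\Pi v$, and \eqref{Lip2} follows.
\end{proof}

Enumerate $\mathbb Q^d=\{x_1,x_2,\dots\}$. Let $\cH_m$ be the span of the functions $K(\cdot-x_i)$, $i\le m$, and let $\cH:=\bigcup_m\cH_m\subset C_c$. Gaussian conditioning on $g(x_1),\dots,g(x_m)$ gives
\begin{equation}\label{split}
g=\xi+g^\perp,
\end{equation}
where $\xi$ has a positive Gaussian density on $\cH_m$ and is independent of $(F,g^\perp)$.

\begin{lem}\label{lem-dense}
$\cH$ is dense in $C_c$ for the norm $\|\cdot\|_*$.
\end{lem}

\begin{proof}
A continuous linear functional on $(C_c,\|\cdot\|_*)$ is given by a signed Radon measure $\nu$ with $\int(1+|x|)^{-3}d|\nu|<\infty$. In particular $\nu$ is tempered. If it annihilates $\cH$, then $K*\nu=0$, so $\widehat K\widehat\nu=0$. Since $\widehat K$ is smooth and has no zeros, $\nu=0$. The Hahn-Banach theorem gives the claim.
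\end{proof}

\begin{prop}\label{prop-T}
Almost surely, $\phi[h]$ is defined for every $h\in C_c$, and
\begin{equation}\label{phih}
G(D^2\phi[h],x)=\Gb(0)+h.
\end{equation}
Moreover, there is a linear map $T:C_c\to C(\R^d)$ such that
\begin{equation}\label{hadamard}
t^{-1}\big(\phi[th_t]-\phi\big)\to Th\qquad\text{whenever }t\downarrow0\text{ and }\|h_t-h\|_*\to0.
\end{equation}
It satisfies $\Pi T=T$, $Th\in\cS(h)$, and the first bound of Definition \ref{defn-model}(i).
\end{prop}

\begin{proof}
Fix $m$ and use \eqref{split}. By Fubini's theorem, for almost every $(F,g^\perp)$ we have $(F,g^\perp+\xi)\in\Omega_0$ for Lebesgue almost every $\xi\in\cH_m$. By \eqref{Lip2}, the maps $\xi\mapsto\Pi\phi^{\delta_j}(F,g^\perp+\xi)|_{B_r}$ are Lipschitz, uniformly in $j$. So they converge for every $\xi$, and the limit is Lipschitz. By Rademacher's theorem, its value at each rational point is differentiable at almost every $\xi$.

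We apply Fubini's theorem again and intersect over $m$. Almost surely, $\phi[h]$ is then defined for all $h\in\cH$. Moreover, for all $m$ and all $x\in\mathbb Q^d$, the map $\cH_m\ni h\mapsto\phi[h](x)$ is differentiable at $0$.

Fix such an $\omega$, for which Proposition \ref{prop-corr} also holds. By Lemma \ref{lem-dense} and \eqref{Lip2}, $\phi[h]$ is defined for all $h\in C_c$. By \eqref{small}, $\delta_j^2\phi^{\delta_j}[h]\to\Gb(0)$, and \eqref{phih} follows by stability.

Put $T_th:=t^{-1}(\phi[th]-\phi)$. By (P1) and \eqref{Lip2},
\[
T_th\in\cS(h),\qquad\sup_{B_r}|T_th-T_th'|\le Cr^2\|h-h'\|_*\quad(r\ge2).
\]
For $h\in\cH$, the functions $T_th$ are therefore precompact, and they converge at rational points as $t\downarrow0$. So they converge to a function $Th$, which is linear in $h\in\cH$. The uniform Lipschitz bound and Lemma \ref{lem-dense} extend $T$ linearly to $C_c$ and give \eqref{hadamard}. The remaining properties follow from stability and \eqref{Lip1}.
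\end{proof}

\subsection{The linearized cell problem}

In this subsection we fix an $\omega$ for which Propositions \ref{prop-corr} and \ref{prop-T} hold. Let $\cL$ be the closure in $C(\R^d)\times C(\R^d)$ of
\[
\{(Th+\ell,h):h\in C_c,\ \ell\text{ affine}\}.
\]
This is a closed linear subspace, and $(v,h)\in\cL$ implies $v\in\cS(h)$. It plays the role of the graph of the linearized operator.

\begin{prop}\label{prop-cell}
Equation \eqref{cell} has a unique bounded solution, and $\lambda^2|\chi^\lambda_{E,t}|\le d\Lambda|E|$. As $t\downarrow0$, it converges to the unique bounded function $\chi_E^\lambda$ such that $(q_E+\chi_E^\lambda,\lambda^2\chi_E^\lambda)\in\cL$.
\end{prop}

\begin{proof}
View \eqref{cell} as an equation for $\phi+t\chi^\lambda_{E,t}$. Then $\phi\pm td\Lambda|E|\lambda^{-2}$ are barriers, so (P2) gives existence and the bound. In both uniqueness statements, the difference $v$ of two solutions satisfies $v\in\cS(\lambda^2v)$, and it vanishes by Lemma \ref{lem-ABP}.

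Put $v_t:=q_E+\chi_{E,t}^\lambda$. Then
\begin{equation}\label{vt}
G(D^2(\phi+tv_t),x)=\Gb(0)+t\lambda^2(v_t-q_E).
\end{equation}
By (P1), $v_t\in\cS(\lambda^2(v_t-q_E))$, so $(v_t)$ is precompact. Let $v=\lim v_{t_n}$ with $t_n\downarrow0$. It remains to show that $(v,\lambda^2(v-q_E))\in\cL$.

\smallskip
\emph{Step 1. Localization.} Fix $R\ge1$ and $\zeta\in C_c(B_{2R})$ with $0\le\zeta\le1$ and $\zeta=1$ on $B_R$. Put $N:=2|E|R^2$, so that $|q_E|\le N$ on $B_{2R}$. The equation
\[
\delta^2W-G(D^2W,x)+\lambda^2\zeta\,(W-\phi^\delta-tq_E)=0
\]
has the barriers $\phi^\delta\pm tN$. So it has a solution $W=\phi^\delta+tw$ with $|w|\le N$. By uniqueness for \eqref{massive},
\[
W=\phi^\delta[th],\qquad\text{where}\quad h:=\lambda^2\zeta\,(w-q_E)\in C_c(B_{2R}).
\]
By (P1), $w\in\cS(\delta^2w+h)$. Hence $w$ converges, along a subsequence of $\delta=\delta_j$, to some $w_t$ with $|w_t|\le N$. Put $h_t:=\lambda^2\zeta(w_t-q_E)$. By \eqref{Lip2} and \eqref{phih},
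\begin{equation}\label{wt}
t\,\Pi w_t=\phi[th_t]-\phi,\qquad G(D^2(\phi+tw_t),x)=\Gb(0)+th_t.
\end{equation}

\emph{Step 2. The limit $t\to0$.} Since $w_t\in\cS(h_t)$, the functions $w_t$ converge to some $w^R$ along a subsequence of $(t_n)$. Then $h_t\to h^R:=\lambda^2\zeta(w^R-q_E)$ in the norm $\|\cdot\|_*$. By \eqref{hadamard} and \eqref{wt}, $\Pi w^R=Th^R$. Thus $(w^R,h^R)\in\cL$.

\smallskip
\emph{Step 3. The limit $R\to\infty$.} By \eqref{vt}, \eqref{wt} and (P1),
\[
v_t-w_t\in\cS\big(\lambda^2(v_t-w_t)+\lambda^2(1-\zeta)(w_t-q_E)\big).
\]
We have $|(1-\zeta)(w_t-q_E)|\le C|E||x|^2\mathbf 1_{\{|x|\ge R\}}$. Lemma \ref{lem-ABP} therefore gives, in the limit $t\to0$,
\[
|v-w^R|\le C|E|\,\big[\,|x|^2\mathbf 1_{\{|x|\ge R\}}\big]_\lambda .
\]
The right side tends to $0$ locally uniformly as $R\to\infty$. So $(w^R,h^R)\to(v,\lambda^2(v-q_E))$, and this pair belongs to $\cL$.
\end{proof}

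\subsection{Proof of Theorem \ref{thm-lin}}

We need one more estimate, which reads off $\Gb$ from an approximate corrector.

\begin{lem}\label{lem-char}
Let $\Phi$ be a random continuous function with $\Phi(x)=o(|x|^2)$ almost surely. Suppose that $G(M+D^2\Phi,x)=h$, where $h$ is continuous and stationary. Then $|\Gb(M)-b|\le C\|h-b\|$ for every $b\in\R$, with $C=C(d,\Lambda)$.
\end{lem}

\begin{proof}
By (P1), $v:=\phi_M^\delta-\delta^{-2}b-\Phi$ belongs to $\cS(\delta^2v+\delta^2\Phi+b-h)$. Lemma \ref{lem-ABP} gives
\[
|\delta^2\phi^\delta_M(0)-b|\le\delta^2|\Phi(0)|+C[\delta^2\Phi]_\delta(0)+C[h-b]_\delta(0).
\]
Take $\delta=\delta_j\to0$. The first two terms on the right tend to $0$ almost surely. By \eqref{rate}, the left side tends to $|\Gb(M)-b|$ almost surely. Fatou's lemma and \eqref{stat} finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-lin}]
Propositions \ref{prop-T} and \ref{prop-cell} give (i) and (ii). Since $\cL$ is a linear space, the uniqueness in Proposition \ref{prop-cell} shows that $\chi^\lambda_E$ is linear in $E$. All the pairs in Definition \ref{defn-model}(ii) belong to $\cL$. So $(T,\chi)$ is a linear model.

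Equation \eqref{cell} is unchanged when an affine function is added to $\phi$. By uniqueness and Proposition \ref{prop-corr}, $\chi^\lambda_{E,t}$ is therefore stationary. By stability it is measurable. The same holds for its limit $\chi^\lambda_E$, and $T$ is measurable by (i). Proposition \ref{prop-model} now provides a matrix $a$, which is deterministic by ergodicity.

Apply Lemma \ref{lem-char} to \eqref{cell}, with $M=tE$, $\Phi=\phi+t\chi_{E,t}^\lambda$ and the constant $\Gb(0)+tb$. Dividing by $t$ and using bounded convergence, we obtain
\begin{equation}\label{limsup}
\limsup_{t\downarrow0}\Big|\frac{\Gb(tE)-\Gb(0)}t-b\Big|\le C\|\lambda^2\chi_E^\lambda-b\|.
\end{equation}
Take $b=\tr(aE)$ and let $\lambda\to0$. By Proposition \ref{prop-model}(i), the derivative of $\Gb$ at $0$ in the direction $E$ exists and equals $\tr(aE)$. This is linear in $E$, and $\Gb$ is Lipschitz on a finite dimensional space. Hence $\Gb$ is differentiable at $0$, with $D\Gb(0)=a$. Now \eqref{limsup} becomes \eqref{key}.
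\end{proof}

\section{The $C^1$ regularity: Proof of Theorem \ref{thm-main}}\label{sect-C1}

By Theorem \ref{thm-lin}, applied to $F(M+\cdot,x)$, the operator $\Gb$ is differentiable at every $M$. For convex or concave $F$ this already implies $\Gb\in C^1$. The general case rests on the following stability property.

\begin{prop}\label{prop-cont}
Let $F_n$, $n\in\mathbb N\cup\{\infty\}$, be random operators on one probability space, jointly independent of $g$. Suppose that they satisfy Assumption \ref{assum-F} with the same constants, and that $F_n\to F_\infty$ locally uniformly, almost surely. Then the effective operators satisfy $D\Gb_n(0)\to D\Gb_\infty(0)$.
\end{prop}

\begin{proof}
We attach the index $n$ to all objects built from $(F_n,g)$, and put $\bar a:=D\Gb_\infty(0)$. It suffices to show that every subsequence has a further subsequence along which the claim holds.

For fixed $\delta$, we have $\phi_n^\delta\to\phi_\infty^\delta$ almost surely. Since \eqref{tail} is uniform in $n$, it follows that $\phi_n\to\phi_\infty$ in probability. Passing to a subsequence, we may assume that this convergence is almost sure. By compactness, we may also assume that the linear models $(T_n,\chi_n)$ converge in law. The limit is a stationary random linear model $(T',\chi')$, which need not be ergodic. Let $\E'$ denote its expectation, $X'$ its bilinear form, and $a'$ the random matrix given by Proposition \ref{prop-model}. We shall prove that $a'=\bar a$ almost surely.

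\smallskip
\emph{Step 1. The first and second minors pass to the limit.} For a bilinear form $X$ and $h_1,h_2,k_1,k_2\in C_c$, write
\[
\det X:=X(h_1,k_1)X(h_2,k_2)-X(h_1,k_2)X(h_2,k_1).
\]
We claim that
\begin{equation}\label{minors}
\E'X'(h_1,k_1)=\E X_\infty(h_1,k_1),\qquad\E'\det X'=\E\det X_\infty.
\end{equation}
Both quantities are bounded continuous functions on the space of linear models. So the left sides are the limits of $\E X_n(h_1,k_1)$ and $\E\det X_n$. By \eqref{Lip2}, $|X_n(h,k)|\le C_k\|h\|_*$ uniformly in $n$. By Lemma \ref{lem-dense}, it is thus enough to compute these limits when $h_1,h_2\in\cH_m$ for some $m$.

Use \eqref{split}, condition on $g^\perp$ and on all the $F_n$, and define
\[
U_n^i(\xi):=\int k_i\,\phi(F_n,g^\perp+\xi)\,dx,\qquad\xi\in\cH_m,\quad i=1,2.
\]
As in the proof of Proposition \ref{prop-T}, for almost every conditioning these functions are defined on all of $\cH_m$ and are Lipschitz, uniformly in $n$. They converge to $U^i_\infty$ almost everywhere, hence locally uniformly. By Theorem \ref{thm-lin}(i),
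\[
X_n(h_j,k_i)=\partial_{h_j}U_n^i(\xi)\qquad\text{for almost every }\xi.
\]
So $\det X_n$ is a fixed linear combination of the $2\times2$ minors of the Jacobian matrix of $(U_n^1,U_n^2)$. For uniformly Lipschitz maps that converge locally uniformly, the Jacobian matrices and their minors converge weakly-$*$ in $L^\infty$. This is the classical weak continuity of minors, see \cite[Chapter 8]{Dac}. We integrate against the Gaussian density of $\xi$, and then remove the conditioning by bounded convergence. This proves \eqref{minors}.

\smallskip
\emph{Step 2. The effective matrix of the limit is deterministic.} Fix a real $\psi\in C_c^\infty(\R^d)$ and $z\in\R^d$, and put $\psi^z:=\psi(\cdot-z)$. Apply \eqref{minors} with
\[
h_1=\psi_R,\qquad h_2=(\psi^z)_R,\qquad k_i=R^{-d}\Delta h_i,
\]
and let $R\to\infty$. Proposition \ref{prop-model}(ii) applies to both $(T',\chi')$ and $(T_\infty,\chi_\infty)$. Since $X_a(\psi^z,\psi^z)=X_a(\psi,\psi)$, we obtain
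\begin{gather*}
\E'X_{a'}(\psi,\psi)=X_{\bar a}(\psi,\psi),\\
\E'\big[X_{a'}(\psi,\psi)^2-X_{a'}(\psi,\psi^z)X_{a'}(\psi^z,\psi)\big]=X_{\bar a}(\psi,\psi)^2-X_{\bar a}(\psi,\psi^z)X_{\bar a}(\psi^z,\psi).
\end{gather*}
As $|z|\to\infty$, the terms involving $\psi^z$ tend to $0$ boundedly, by the Riemann-Lebesgue lemma. Hence $X_{a'}(\psi,\psi)$ has zero variance, and equals $X_{\bar a}(\psi,\psi)$ almost surely.

Let $\psi$ run through a countable family which is dense in $L^2$. Then, almost surely,
\[
\int\Big(\frac{|p|^2}{p\cdot a'p}-\frac{|p|^2}{p\cdot\bar ap}\Big)|\widehat\psi(p)|^2\,dp=0\qquad\text{for all real }\psi\in L^2(\R^d).
\]
The function in parentheses is even and continuous away from $0$, so it vanishes. Thus $a'=\bar a$.

\smallskip
\emph{Step 3. Conclusion.} Fix $E$ and put $b:=\tr(\bar aE)$. By \eqref{key} and the convergence in law, for every $\lambda$,
\[
\limsup_{n\to\infty}\big|\tr(D\Gb_n(0)E)-b\big|\le C\lim_{n\to\infty}\|\lambda^2\chi^\lambda_{n,E}-b\|=C\|\lambda^2\chi'^{\,\lambda}_E-b\|.
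\]
By Step 2 and Proposition \ref{prop-model}(i), the right side tends to $0$ as $\lambda\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
If $M_n\to M_\infty$, apply Proposition \ref{prop-cont} to $F_n(A,x):=F(M_n+A,x)$. This gives $D\Gb(M_n)\to D\Gb(M_\infty)$, so $\Gb\in C^1$.

Next, let $\mathcal F$ be the set of deterministic operators which are independent of $x$, satisfy Assumption \ref{assum-F}(i), and vanish at $0$. It is a compact metric space for locally uniform convergence. By Proposition \ref{prop-cont}, the map $\Psi:F\mapsto D\Gb(0)$ is continuous on $\mathcal F$, hence uniformly continuous. It depends only on $d,\Lambda,K$. For any $F$ as in the statement, put $F_M:=F(M+\cdot)-F(M)\in\mathcal F$. Then $D\Gb(M)=\Psi(F_M)$ and $\sup|F_M-F_{M'}|\le2d\Lambda|M-M'|$. This gives the uniform modulus.
\end{proof}

\section{The optimal diffusions: Proof of Theorem \ref{thm-control}}\label{sect-control}

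Fix an $\omega$ for which $g$ is locally H\"older continuous and the convergence in Proposition \ref{prop-hom} holds. The operators $F$ and $\Gb$ are convex. By the estimates of Evans-Krylov and Caffarelli \cite[Chapters 6 and 8]{CC}, the solutions of \eqref{pde} and \eqref{hom} with H\"older continuous $f$ are locally $C^{2,\alpha}$ in $U$. By Theorem \ref{thm-main}, the matrix $\bar a:=D\Gb(D^2\bar u)$ is continuous in $U$, and $I\le\bar a\le\Lambda I$.

Let $(Y^\e)$ be asymptotically optimal, with diffusion matrices $a^\e_s$ and exit times $\tau^\e$. Write $\widetilde Y^\e_t:=Y^\e_{t\wedge\tau^\e}$. By the definition of $F^*$, the process
\[
A_t^\e:=\int_0^{t\wedge\tau^\e}\Big[F\big(D^2u^\e(Y^\e_s),Y_s^\e/\e\big)+F^*(a^\e_s,Y_s^\e/\e)-\tr\big(a^\e_sD^2u^\e(Y^\e_s)\big)\Big]ds
\]
is nondecreasing. It\^o's formula gives $\mathbf EA^\e_\infty=u^\e(x_0)-J^\e(Y^\e)\to0$.

Fix $w\in C_c^\infty(U)$ and $\theta\in\R$, and put $f_\theta:=\Gb(D^2\bar u+\theta D^2w)$. This function is H\"older continuous and compactly supported in $U$. Let $u_\theta^\e$ solve \eqref{pde} with $f=f_\theta$. By Proposition \ref{prop-hom}, $u^\e_\theta-u^\e\to\theta w$ uniformly. For every matrix $a$ we have
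\[
\tr(aD^2u_\theta^\e(x))\le F^*(a,x/\e)+g(x/\e)+f_\theta(x).
\]
Hence, by It\^o's formula,
\begin{equation}\label{super}
(u_\theta^\e-u^\e)(\widetilde Y^\e_t)-\int_0^tf_\theta(\widetilde Y^\e_s)\,ds-A_t^\e\quad\text{is a supermartingale}.
\end{equation}

The laws of $Y^\e$ are tight. Any limit point $Y$ is a continuous martingale with $2I\le d\langle Y\rangle_t/dt\le2\Lambda I$. Since $\partial U$ is smooth, $Y$ leaves $\overline U$ immediately after hitting $\partial U$. So, along the same subsequence, $\widetilde Y^\e$ converges in law to the stopped process $\widetilde Y$. By \eqref{super}, $\theta w(\widetilde Y_t)-\int_0^tf_\theta(\widetilde Y_s)\,ds$ is a supermartingale.

As $\theta\to0$, we have $f_\theta/\theta\to\tr(\bar aD^2w)$ boundedly. Divide by $|\theta|$, and let $\theta\to0$ through both signs. We find that
\[
w(\widetilde Y_t)-\int_0^t\tr(\bar aD^2w)(\widetilde Y_s)\,ds\quad\text{is a martingale for every }w\in C_c^\infty(U).
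\]
The martingale problem with continuous uniformly elliptic coefficients is well posed, see \cite[Chapters 7 and 10]{SV}. By localization, this determines the law of $\widetilde Y$. So the whole family converges. \qed

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{lem-ABP}]
By scaling and translation, it suffices to take $\delta=1$ and to estimate $v(0)$. Put $R^2:=8d\Lambda$. Given $y$, let $m:=\max_{\overline B_R(y)}v^+$ and
\[
\varphi(x):=mR^{-2}\big(2d\Lambda+|x-y|^2\big).
\]
Then $\cP^+(D^2\varphi)\le\varphi$, and $\varphi\ge v$ on $\partial B_R(y)$. So $\cP^+(D^2(v-\varphi)^+)\ge-|h|$ in $B_R(y)$. The ABP estimate gives
\[
v(y)\le\tfrac14m+C\|h\|_{L^d(B_R(y))}.
\]
Choose $c_1$ with $e^{c_1R}=2$. The quantity $S:=\sup_ye^{-c_1|y|}v^+(y)$ is finite, and the last inequality yields
\[
S\le\tfrac12S+C\Big(\int e^{-c_1d|x|}|h|^d\,dx\Big)^{1/d}.
\]
This bounds $v(0)$. For the last assertion, apply the result to $v$ and $-v$.
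\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-hom}]
We use two known facts about a random operator $H$ which satisfies Assumption \ref{assum-F}, with an arbitrary Lipschitz constant in $x$ and with $|H(0,\cdot)|\le K_0$. First, $H$ homogenizes in the sense of the statement, to an operator $\overline H$ with the same ellipticity constants \cite{CSW,AS1}. Second, suppose that $\overline H(0)=0$, and let $w$ solve $H(D^2w,x)=0$ in $B_R$ with zero boundary values. The main theorem of \cite{AS1} gives, after rescaling,
\begin{equation}\label{AS}
\P\Big(\sup_{B_R}|w|\ge CR^{2-\alpha_0}\Big)\le Ce^{-cR},\qquad R\ge1.
\end{equation}
Here $\alpha_0\in(0,1]$, $c$ and $C$ depend only on $d,\Lambda,r_0,K_0$, and not on the regularity of $H$ in $x$.

For $s\ge1$, let $g_s$ be obtained by truncating $g$ at the levels $\pm s$ and then mollifying at scale $1/s$. It is bounded by $s$ and Lipschitz, and its range of dependence is bounded uniformly in $s$. Since $g$ is Gaussian and $K$ is H\"older continuous, $\|g-g_s\|\le Cs^{-\gamma}$ for some $\gamma>0$. Put $G_s:=F-g_s$. Let $\Gb_s$ be its effective operator, and let $\phi^\delta_{M,s}$ solve \eqref{massive} for $G_s$.

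Let $W$ solve $G_s(M+D^2W,x)=\Gb_s(M)$ in $B_R$ with zero boundary values. The operator $s^{-1}[G_s(M+sA,x)-\Gb_s(M)]$ satisfies the hypotheses of \eqref{AS}, with $K_0$ independent of $s$. Hence $\sup|W|\le CsR^{2-\alpha_0}$ outside an event of probability $Ce^{-cR}$.

Put $\tilde\phi:=\phi^\delta_{M,s}-\delta^{-2}\Gb_s(M)$. Constant barriers give $|\tilde\phi|\le C_1s\delta^{-2}$. In $B_R$, the function $v:=\tilde\phi-W$ belongs to $\cS(\delta^2v+\delta^2W)$. The maximum principle gives
\[
|v(x)|\le\sup|W|+C_1s(\delta R)^{-2}\big(2d\Lambda\delta^{-2}+|x|^2\big).
\]
For small $\delta$, choose $R:=\delta^{-1-\alpha_0/4}$. Using the deterministic bound on $\tilde\phi$ on the exceptional event, we obtain
\begin{equation}\label{rates}
\Big(\E\sup_Q|\delta^2\phi^\delta_{M,s}-\Gb_s(M)|^d\Big)^{1/d}\le Cs\delta^{\alpha_0/2}.
\end{equation}
After enlarging $C$, this holds for all $\delta\le1$. On the other hand, (P1), Lemma \ref{lem-ABP} and \eqref{stat} give, uniformly in $M$,
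\begin{equation}\label{trunc}
\Big(\E\sup_Q|\delta^2\phi^\delta_{M,s}-\delta^2\phi_M^\delta|^d\Big)^{1/d}\le Cs^{-\gamma}.
\end{equation}
Letting $\delta\to0$, we see that $\Gb_s$ converges uniformly to some $\Gb$, with $|\Gb_s-\Gb|\le Cs^{-\gamma}$. The choice $s=\delta^{-\alpha_0/4}$ in \eqref{rates} and \eqref{trunc} proves \eqref{rate}.

Let $u_s^\e$ solve \eqref{pde} with $g_s$ in place of $g$. By the ABP estimate and the ergodic theorem, almost surely, for every integer $s$,
\[
\limsup_{\e\to0}\sup_U|u^\e-u^\e_s|\le C_U\|g-g_s\|.
\]
Since $G_s$ homogenizes and $\Gb_s\to\Gb$ uniformly, $u^\e\to\bar u$.

Finally, suppose that $F$ is convex. Then the $\phi^\delta_M$ are classical solutions, and $\frac12(\phi^\delta_{M_1}+\phi^\delta_{M_2})$ is a supersolution of \eqref{massive} for $M=\frac12(M_1+M_2)$. By Lemma \ref{lem-ABP} it lies above $\phi^\delta_M$. By \eqref{rate}, $\Gb$ is convex.
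\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-corr}]
Put $f^\delta:=\delta^2\phi^\delta-\Gb(0)$. By \eqref{rate}, stationarity and the Borel-Cantelli lemma, $f^{\delta_j}\to0$ almost surely. Fix a small $\delta$, let $R:=1/\delta$, and define
\[
v:=(\delta/2)^{-2}f^{\delta/2}-\delta^{-2}f^\delta.
\]
This is a stationary field, and it differs from $\phi^{\delta/2}-\phi^\delta$ by a constant. By (P1),
\[
v\in\cS(f^{\delta/2}-f^\delta)=\cS(\delta^2v-3f^{\delta/2}).
\]
Define
\[
Z:=\sup_y\frac{|v(y)|}{R^2+|y|^2}+R^{-1}\|f^{\delta/2}-f^\delta\|_{L^d(B_{2R})}.
\]
Cover $\R^d$ by cubes of side $R$, and apply Lemma \ref{lem-ABP} and \eqref{stat} on each of them. Since $\sum_{z\in\Z^d}(1+|z|^2)^{-d}<\infty$, \eqref{rate} gives $\E Z^d\le C\delta^{\alpha d}$.

We now use the second derivative estimate of Lin \cite{Lin}, in the viscosity form of \cite[Section 7.1]{CC}. It gives $\mu=\mu(d,\Lambda)\in(0,1]$ with the following property. For every $t>0$ and every $x\in B_R$ outside a set of measure at most $CR^d(Z/t)^\mu$, there is an affine function $\ell$ such that
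\[
|v(y)-\ell(y)|\le t|y-x|^2\qquad\text{for }y\in B_{2R}.
\]
If $t\ge Z$, then $|\ell|\le CtR^2$ on $B_{2R}$. So $|v(y)|+|\ell(y)|\le Ct|y|^2$ outside $B_{2R}$, and the last inequality holds on all of $\R^d$ with $Ct$ in place of $t$. Consequently, $\cN(v(\cdot+z))\le C_2t$ for every unit cube $z+Q$ that contains such a point $x$.

Therefore, among the unit cubes $z+Q\subset B_R$ with $z\in\Z^d$, the proportion with $\cN(v(\cdot+z))>C_2t$ is at most $C(Z/t)^\mu$. This bound is trivial when $t<Z$. Take $t=\delta^{\alpha/2}$ and take expectations. By stationarity,
\[
\P\big(\cN(\phi^{\delta/2}-\phi^\delta)>C_2\delta^{\alpha/2}\big)\le C\delta^{\alpha\mu/2}.
\]
Summing over $\delta=\delta_j$ shows that $\Pi\phi^{\delta_j}$ converges almost surely in the seminorm $\cN$, and proves \eqref{tail}. Each $\phi^{\delta_j}$ grows at most linearly, so $\phi(x)=o(|x|^2)$. The equation for $\phi$ follows by stability, and the translation property follows from the stationarity of $\phi^{\delta_j}$.
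\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AW} M. Aizenman and J. Wehr, Rounding effects of quenched randomness on first-order phase transitions, \emph{Comm. Math. Phys.} 130 (1990).

\bibitem{AFK} S. Armstrong, S. J. Ferguson and T. Kuusi, Homogenization, linearization and large-scale regularity for nonlinear elliptic equations, arXiv:1805.00467.

\bibitem{AFK2} S. Armstrong, S. J. Ferguson and T. Kuusi, Higher-order linearization and regularity in nonlinear homogenization, arXiv:1910.03987.

\bibitem{AL} S. Armstrong and J. Lin, Optimal quantitative estimates in stochastic homogenization for elliptic equations in nondivergence form, arXiv:1602.03813.

\bibitem{ASS} S. N. Armstrong, L. Silvestre and C. K. Smart, Partial regularity of solutions of fully nonlinear, uniformly elliptic equations, \emph{Comm. Pure Appl. Math.} 65 (2012).

\bibitem{AS1} S. N. Armstrong and C. K. Smart, Quantitative stochastic homogenization of elliptic equations in nondivergence form, \emph{Arch. Ration. Mech. Anal.} 214 (2014); corrected version, arXiv:1306.5340.

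\bibitem{AS2} S. N. Armstrong and C. K. Smart, Regularity and stochastic homogenization of fully nonlinear equations without uniform ellipticity, \emph{Ann. Probab.} 42 (2014).

\bibitem{BD} Y. Bakhtin and D. Dow, Differentiability of the effective Lagrangian for Hamilton-Jacobi-Bellman equations in dynamic random environments, arXiv preprint (2023).

\bibitem{CC} L. A. Caffarelli and X. Cabr\'e, \emph{Fully Nonlinear Elliptic Equations}, American Mathematical Society, 1995.

\bibitem{CS} L. A. Caffarelli and P. E. Souganidis, Rates of convergence for the homogenization of fully nonlinear uniformly elliptic pde in random media, \emph{Invent. Math.} 180 (2010).

\bibitem{CSW} L. A. Caffarelli, P. E. Souganidis and L. Wang, Homogenization of fully nonlinear, uniformly elliptic and parabolic partial differential equations in stationary ergodic media, \emph{Comm. Pure Appl. Math.} 58 (2005).

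\bibitem{Dac} B. Dacorogna, \emph{Direct Methods in the Calculus of Variations}, 2nd ed., Springer, 2008.

\bibitem{Evans} L. C. Evans, The perturbed test function method for viscosity solutions of nonlinear PDE, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 111 (1989).

\bibitem{FO} C. Finlay and A. M. Oberman, Approximate homogenization of convex nonlinear elliptic PDEs, arXiv:1710.10309.

\bibitem{FN} J. Fischer and S. Neukamm, Optimal homogenization rates in stochastic homogenization of nonlinear uniformly elliptic equations and systems, \emph{Arch. Ration. Mech. Anal.} 242 (2021).

\bibitem{GH} C. E. Guti\'errez and Q. Huang, Partial $C^{2,\alpha}$ and $W^{2,VMO}$ regularity for nondifferentiable fully nonlinear elliptic equations and Isaacs equations, arXiv:2611.00137.

\bibitem{IL} H. Ishii and P.-L. Lions, Viscosity solutions of fully nonlinear second-order elliptic partial differential equations, \emph{J. Differential Equations} 83 (1990).

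\bibitem{JRS} C. Janjigian, F. Rassoul-Agha and T. Sepp\"al\"ainen, Differentiability of the shape function in the planar corner growth model, arXiv:2611.33433.

\bibitem{Lin} F.-H. Lin, Second derivative $L^p$-estimates for elliptic equations of nondivergent type, \emph{Proc. Amer. Math. Soc.} 96 (1986).

\bibitem{Mane} R. Ma\~n\'e, Generic properties and problems of minimizing measures of Lagrangian systems, \emph{Nonlinearity} 9 (1996).

\bibitem{OAI} OpenAI, Strict convexity and differentiability of the planar exponential first-passage limit shape, preprint (2026), github.com/openai/math.

\bibitem{PV} G. C. Papanicolaou and S. R. S. Varadhan, Diffusions with random coefficients, in \emph{Statistics and Probability: Essays in Honor of C. R. Rao}, North-Holland, 1982.

\bibitem{SV} D. W. Stroock and S. R. S. Varadhan, \emph{Multidimensional Diffusion Processes}, Springer, 1979.

\end{thebibliography}

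\end{document}
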